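# A sharp isoembolic inequality for all compact rank one symmetric spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a lower bound for the volume of an arbitrary closed Riemannian manifold in terms of its injectivity radius and the mean Morse index of its geodesics. Equality holds exactly for the compact rank one symmetric spaces. The bound comes from a sharp comparison for the average volume of balls of every radius, which also gives a sharp bound for the total scalar curvature. Nothing is assumed about curvature or closed geodesics. Berger's isoembolic inequality, the Berger–Green inequality and the Blaschke conjecture all follow.

## 1. Introduction

Throughout, $M$ is a closed connected smooth Riemannian manifold of dimension $n\ge2$. We write inj and conj for its injectivity and conjugate radii, and $\overline{\rm Scal}$ for its average scalar curvature. CROSS means compact rank one symmetric space.

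### Known results

The Blaschke conjecture says that ${\rm inj}={\rm diam}$ only for a CROSS. Green [G] proved it for surfaces. LeBrun and Mason [LM] gave a twistor proof of his theorem, and remarked that their methods were unlikely to reach higher dimensions. Berger, Kazdan, Weinstein and Yang proved the conjecture for spheres and real projective spaces [Bes, McK].

Behind these results lie two inequalities valid on *every* closed manifold:

- Berger's isoembolic inequality [Ber, BK]: ${\rm Vol}(M)\ge({\rm inj}/\pi)^n|S^n|$.
- The Berger–Green inequality [G]: $\overline{\rm Scal}\le n(n-1)(\pi/{\rm conj})^2$.

Both are sharp only in constant curvature. On the projective spaces, Berger's bound is too small by a factor exponential in $n$.

Croke [C1] showed that balls of radius $r\le{\rm inj}$ have average volume at least $(r/\pi)^n|S^n|$. This is sharp only when the ball fills a round sphere. In the absence of conjugate points, he proved the Euclidean lower bound in the limit $r\to\infty$ [C2].

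Recently Song [S] proved the Blaschke conjecture for manifolds with an entire adapted complex structure. He reports that on October 6, 2026, OpenAI released a preprint claiming the full conjecture. I have not seen that preprint, and I claim no priority for the conjecture itself.

### New results

Let $\mu$ be the Liouville probability measure on the unit tangent bundle $SM$, and let $\gamma_v$ be the geodesic with initial velocity $v$. The Morse index of $\gamma_v|_{[0,L]}$ is the number of conjugate times in the open interval $(0,L)$, counted with multiplicity. Define the **mean index**
$$\kappa(L)=\int_{SM}{\rm ind}\big(\gamma_v|_{[0,L]}\big)\,d\mu(v).$$
If $L\le2\,{\rm conj}$, then $0\le\kappa(L)\le n-1$ (Lemma 2).

**Theorem A.** *For every closed connected Riemannian $n$-manifold, with $\kappa=\kappa(2\,{\rm inj})$,*
$$
{\rm Vol}(M)\ \ge\ \Big(\frac{2\,{\rm inj}}{\pi}\Big)^{n}\,|S^{n-1}|\int_0^{\pi/2}\sin^{n-1}t\,\cos^{\kappa}t\,dt .
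$$
*Equality holds if and only if $M$ is, up to scale, one of $S^n$, $\mathbb{RP}^n$, $\mathbb{CP}^{n/2}$, $\mathbb{HP}^{n/4}$, $\mathbb{OP}^2$ with its standard metric.*

Replacing $\kappa$ by $n-1$ gives Berger's inequality.

Call a CROSS of diameter $\pi/2$ a **model**. In a model, every geodesic of length $\pi$ has the same index $k$, and the volume density in polar coordinates is $\sin^{n-1}r\cos^kr$.

| model | $\mathbb{RP}^n$ | $\mathbb{CP}^{n/2}$ | $\mathbb{HP}^{n/4}$ | $\mathbb{OP}^2$ | $S^n$ |
|---|---|---|---|---|---|
| $k$ | $0$ | $1$ | $3$ | $7$ | $n-1$ |

Let $j(v,r)$ be the polar volume density of $M$ in the direction $v$. Theorem A follows from a comparison at every radius.

**Theorem B.** *Scale $M$ so that ${\rm conj}\ge\pi/2$, and put $\kappa=\kappa(\pi)$. Then:*

1. *For $0<r<\pi/2$,*
$$\int_{SM}\log j(v,r)\,d\mu\ \ge\ \log\big(\sin^{n-1}r\,\cos^\kappa r\big).$$
2. *For $0<r\le\min({\rm inj},\pi/2)$,*
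$$\frac1{{\rm Vol}(M)}\int_M{\rm Vol}\,B(x,r)\,dx\ \ge\ |S^{n-1}|\int_0^r\sin^{n-1}t\,\cos^\kappa t\,dt.$$
3. $\overline{\rm Scal}\le n(n-1+3\kappa)$.

*Equality in any one of these, at any one radius, holds if and only if $M$ is locally isometric to a model.*

Even without the index, this sharpens Croke's estimates.

**Corollary C.** *If ${\rm conj}<\infty$ and $0<r\le{\rm inj}$, the average volume of $r$-balls is at least the volume of an $r$-ball in the sphere of curvature $(\pi/{\rm conj})^2$. Equality holds exactly when $M$ has that constant curvature.*

*If $M$ has no conjugate points, then for every $r>0$ the average volume of $r$-balls in the universal cover is at least the Euclidean volume. Equality holds exactly when $M$ is flat.*

A manifold is *Zoll* if all its geodesics are closed with the same least period $\ell$. All geodesic segments of length $\ell$ then have the same index, called the index of $M$.

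**Corollary D.**

1. *A simply connected Zoll manifold of index $k$ satisfies*
$$\overline{\rm Scal}\le n(n-1+3k)\Big(\frac{\pi}{2\,{\rm conj}}\Big)^2,$$
*with equality if and only if it is a CROSS.*
2. *(Blaschke conjecture.) If ${\rm inj}={\rm diam}$, then $M$ is a CROSS.*

To my knowledge, Theorems A and B and Corollaries C and D(1) are new. On a Blaschke manifold the geodesic flow is periodic, and the conjugate points have fixed positions and multiplicities. Theorems A and B assume none of this: the flow is arbitrary, and the number and positions of conjugate points vary from one geodesic to another.

### Method

Section 3 shows that if a geodesic of length $\pi$ has index $k$, then the $n-1-k$ largest singular values of its Jacobi tensor are large on average. This combines two known ideas. One is the determinant inequality of Berger and Kazdan [BK]. The other is Wilking's reduction of the Jacobi equation modulo a space of Jacobi fields [W].

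Section 4 averages over $SM$ and obtains an integrated differential inequality for $\int\log j\,d\mu$. This inequality is linear in $k$, which is why only the mean index appears. Section 5 turns it into a monotonicity formula. Section 6 treats equality, and Section 7 deduces the remaining statements.

An independent appendix disproves the second assertion of the conjecture at the end of [LM].

## 2. Jacobi tensors

In Sections 2–6 we assume ${\rm conj}\ge\pi/2$. Put
$$m=n-1,\qquad k(v)={\rm ind}(\gamma_v|_{[0,\pi]}),\qquad \kappa=\int k\,d\mu .$$
The function $k$ is lower semicontinuous, hence measurable.

Along $\gamma_v$, identify the normal spaces with $\mathbb R^m$ by a parallel orthonormal frame. The Jacobi equation becomes $Y''+R(t)Y=0$ with $R(t)$ symmetric. Let $t\mapsto A(s,t)=A_v(s,t)$ be the matrix solution with
$$A(s,s)=0,\qquad \partial_tA(s,s)=I.$$
Then $j(v,r)=\det A_v(0,r)$. If $\phi_s$ is the geodesic flow, then $A_v(s,s+r)=A_{\phi_sv}(0,r)$. This matrix is invertible for $0<r<\pi/2$.

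Write $\sigma_1\ge\dots\ge\sigma_m$ for the singular values of a matrix, and set
$$\Sigma_l=\sigma_1\cdots\sigma_l,\qquad \Sigma_0=1.$$

For any two matrix solutions $Y,B$, the Wronskian $Y^TB'-Y'^TB$ is constant. If $Y$ vanishes at some time, then $Y^TY'$ is symmetric. So wherever such a $Y$ is invertible,
$$(Y^{-1}B)'=Y^{-1}Y^{-T}\,(Y^TB'-Y'^TB).\tag{1}$$

**Lemma 1.** *For $0<t-s<\pi/2$,*
$$\partial_s\partial_t\log\det A(s,t)=\sum_{i=1}^m\sigma_i(A(s,t))^{-2}.$$

*Proof.* Take $Y=A(s,\cdot)$ and $B=\partial_sA(s,\cdot)$ in (1). Since $B(s)=-I$, the Wronskian is $I$. Thus $\partial_t(A^{-1}\partial_sA)=A^{-1}A^{-T}$. Take traces. ∎

**Lemma 2.** *We have $k(v)\le m$. There is a constant $C$ such that for all $v\in SM$, $0<r<\pi/2$ and $0\le l\le m$,*
$$\Big|\log\frac{\Sigma_l(A_v(0,r))}{\sin^lr}\Big|\le C\big(1+|\log\cos r|\big).\tag{2}$$

*Proof.* The index form is nonnegative on every interval of length $\pi/2$. So on $[0,\pi]$ it is nonnegative on the normal fields that vanish at $\pi/2$. These have codimension $m$, which gives $k(v)\le m$.

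Write $A=A_v(0,\cdot)$. By compactness $\|A(r)\|\le C\sin r$, which gives the upper bound in (2).

Since $\Sigma_l\ge j^{l/m}$, the lower bound follows once we show $j\ge c(\sin r\cos r)^m$ for some $c>0$. For $r\le\pi/4$ this holds by compactness. For $r\ge\pi/4$, put $\varepsilon=\pi/2-r$. Take a Jacobi field $J$ on $[0,r]$ with $J(0)=0$, and extend it linearly to the value zero at $\pi/2$. Nonnegativity of the index form gives
$$\langle J'(r),J(r)\rangle+(\varepsilon^{-1}+C)|J(r)|^2\ge0.$$
Hence $\partial_r\log j={\rm tr}(A'A^{-1})\ge-m(\varepsilon^{-1}+C)$. Integrating from $\pi/4$ gives $j\ge c\,\varepsilon^m$. ∎

## 3. An inequality along one geodesic

For $0<\rho<1$ and $0<\theta<\pi/2$, define $s=s(\rho,\theta)\in(0,\pi/2)$ and $t=t(\rho,\theta)\in(\pi/2,\pi)$ by
$$\cot s=\rho\cot\theta,\qquad\cot t=-\rho\tan\theta.\tag{3}$$
The subtraction formula for the cotangent gives
$$\cot(t-s)=c\,\sin2\theta,\qquad c=\frac{1-\rho^2}{2\rho}.\tag{4}$$
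In particular $0<t-s<\pi/2$. As $\rho$ varies, $c$ takes every positive value.

For $v\in SM$, put $l=m-k(v)$ and
$$\Lambda_v(s,t)=\log\frac{\Sigma_l(A_v(s,t))}{\sin^l(t-s)}.$$

**Proposition 3.** *For every $v\in SM$ and $0<\rho<1$,*
$$\int_0^{\pi/2}\Lambda_v\big(s(\rho,\theta),t(\rho,\theta)\big)\,d\theta\ge0.$$

*Proof.* The integral converges absolutely by (2) and (4). We may assume $l\ge1$. Put $Y(t)=A(0,t)$.

**Step 1: removing the conjugate points.** Let $t_0\in[0,\pi]$, and let $P$ be the orthogonal projection onto $\ker Y(t_0)$. The matrix
$$\widetilde Y(t)=\frac{Y(t)P}{t-t_0}+Y(t)(I-P)$$
is smooth across $t_0$, with $\widetilde Y(t_0)=Y'(t_0)P+Y(t_0)(I-P)$.

This value is invertible. Indeed, $Y'(t_0)$ is injective on $\ker Y(t_0)$. It also maps this kernel into the orthogonal complement of the image of $Y(t_0)$, because $Y^TY'$ is symmetric. So for $t\ne t_0$ near $t_0$,
$$Y(t)^{-T}=\widetilde Y(t)^{-T}\Big(\frac{P}{t-t_0}+I-P\Big).\tag{5}$$

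The kernels of $Y(t_0)$ for $0<t_0<\pi$ span a space of dimension at most $k(v)$. Choose a linear isometric embedding $\iota:\mathbb R^l\to\mathbb R^m$ whose image is orthogonal to all of them. By (5),
$$E(t)=Y(t)^{-T}\iota$$
extends to a smooth family of injective maps on the whole interval $(0,\pi)$.

Formula (5) at $t_0=0$ and $t_0=\pi$ gives $\|E(t)\|\le C/\sin t$. Also $Y^TE=\iota$ and $Y$ is bounded, so $E^TE$ is bounded below. Therefore the matrix $N(t)=\sin^2t\;E(t)^TE(t)$ satisfies
$$C^{-1}\sin^2t\;I\le N(t)\le C\,I.\tag{6}$$

**Step 2: a determinant bound.** Apply (1) with $B=A(s,\cdot)$. The Wronskian is $Y(s)^T$. Multiplying by $\iota^T$ on the left and by $E(s)$ on the right gives
$$\partial_t\big(E(t)^TA(s,t)E(s)\big)=E(t)^TE(t).$$
This holds away from the finitely many conjugate times, and so on all of $(0,\pi)$ by continuity. For $0<s<t<\pi$ we obtain
$$E(t)^TA(s,t)E(s)=\int_s^tE(\tau)^TE(\tau)\,d\tau.$$

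Write $E=Q\,(E^TE)^{1/2}$, where $Q$ is an isometric embedding. Since $|\det(Q(t)^TA\,Q(s))|\le\Sigma_l(A)$, we have
$$\Sigma_l(A(s,t))\ge\frac{\det\int_s^tE^TE\,d\tau}{\sqrt{\det(E^TE)(s)\,\det(E^TE)(t)}}.\tag{7}$$

Use the coordinate $y=-\cot\tau\in\mathbb R$, and let $h(y)=\log\det N(\tau)$. Then
$$E^TE\,d\tau=N\,dy,\qquad y_t-y_s=\frac{\sin(t-s)}{\sin s\,\sin t}.$$
The function $\log\det$ is concave on positive definite matrices. Jensen's inequality in (7) therefore gives
$$\Lambda_v(s,t)\ge\frac1{y_t-y_s}\int_{y_s}^{y_t}h\,dy-\frac{h(y_s)+h(y_t)}2.\tag{8}$$

**Step 3: cancellation.** Along the curve (3),
$$y_s=-\rho\cot\theta,\qquad y_t=\rho\tan\theta,\qquad y_t-y_s=\frac{\rho}{\sin\theta\cos\theta}.$$
Integrate (8) in $\theta$. By substitution, the integral of $\frac12(h(y_s)+h(y_t))$ is
$$\int_{\mathbb R}h(y)\,\frac{\rho\,dy}{2(\rho^2+y^2)}.\tag{9}$$
This converges absolutely, because $|h(y)|\le C\log(2+|y|)$ by (6).

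Now consider the first term on the right of (8). A point $y>0$ lies in $[y_s,y_t]$ exactly when $\theta\ge\arctan(y/\rho)$. So $h(y)$ receives the total weight
$$\int_{\arctan(y/\rho)}^{\pi/2}\frac{\sin\theta\cos\theta}{\rho}\,d\theta=\frac{\rho}{2(\rho^2+y^2)}.$$
The same holds for $y<0$, by the symmetry $\theta\mapsto\pi/2-\theta$. By Fubini's theorem this term also integrates to (9). The two terms cancel. ∎

## 4. Averaging over the unit tangent bundle

For $0<r<\pi/2$, define
$$F(r)=\int\log j(v,r)\,d\mu,\qquad u(r)=F(r)-m\log\sin r-\kappa\log\cos r,$$
$$G=-u''+\frac{8u}{\sin^22r}.$$
These functions are smooth. Theorem B(1) says that $u\ge0$.

Since $\mu$ is invariant under the flow, $\int\log\det A_v(s,t)\,d\mu=F(t-s)$. So Lemma 1 gives, for every $s$,
$$-F''(r)=\int\sum_i\sigma_i(A_v(s,s+r))^{-2}\,d\mu.\tag{10}$$

**Proposition 4.** *For each $r\in(0,\pi/2)$, the negative part of $G(\tau)\cot^2\tau$ is integrable on $(r,\pi/2)$, and*
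$$\mathcal I(r):=\int_r^{\pi/2}G(\tau)\cot^2\tau\,d\tau\in[0,+\infty].$$

*Proof.* For $\sigma,b>0$ we have
$$\sigma^{-2}\ge b^{-2}\big(1-2\log(\sigma/b)\big),\tag{11}$$
with equality only if $\sigma=b$.

Let $r=t-s\in(0,\pi/2)$, and let $\sigma_i$ be the singular values of $A_v(s,t)$. Apply (11) with $b=\sin r$ to the $m-k(v)$ largest, and with $b=\sin r\cos r$ to the other $k(v)$. Adding, and using $(\sin r\cos r)^{-2}=\sin^{-2}r+\cos^{-2}r$, we get
$$
\sum_i\sigma_i^{-2}=\frac m{\sin^2r}+\frac{k(v)}{\cos^2r}
-\frac8{\sin^22r}\log\frac{\det A_v(s,t)}{\sin^mr\,\cos^{k(v)}r}
+\frac{2\Lambda_v(s,t)}{\cos^2r}+\delta_v(s,t).
$$
Here $\delta_v(s,t)\ge0$ is the sum of the defects in (11). It vanishes only if every $\sigma_i$ equals $\sin r$ or $\sin r\cos r$.

Integrate over $SM$ and use (10). The result is
$$G(r)\cos^2r=2\int\Lambda_v(s,t)\,d\mu+\cos^2r\int\delta_v(s,t)\,d\mu.\tag{12}$$
The left side depends only on $r=t-s$. Denote it by $f(x)$, where $x=\cot r$. By (2) and (12),
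$$f(x)\ge-C\big(1+\log^+(1/x)\big).\tag{13}$$

Now integrate (12) along the curve (3). The bound (2) allows us to exchange the integrals in $v$ and $\theta$. Proposition 3 and (4) then give, for every $c>0$,
$$\int_0^c\frac{f(x)\,dx}{\sqrt{c^2-x^2}}=\int_0^{\pi/2}f(c\sin2\theta)\,d\theta\ge0.$$

Multiply by $c/\sqrt{a^2-c^2}$ and integrate over $0<c<a$. We have
$$\int_x^a\frac{c\,dc}{\sqrt{(a^2-c^2)(c^2-x^2)}}=\frac\pi2,$$
and the negative part of $f$ is integrable on $(0,a)$ by (13). So we may exchange the integrals, and we find
$$\int_0^af(x)\,dx\ge0\qquad\text{for all }a>0.$$
For $a=\cot r$, the substitution $x=\cot\tau$ turns this integral into $\mathcal I(r)$. ∎

## 5. Monotonicity

Put
$$\psi(r)=1+(\pi-2r)\cot2r.$$
Direct differentiation gives $\psi''=8\psi/\sin^22r$. In the variable $x=\cot r$ we have $\psi=1+(x-x^{-1})\arctan x$. Since $\arctan x=\int_0^1x\,(1+x^2z^2)^{-1}dz$, this becomes
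$$\psi(r)=p(r)\cot^2r,\qquad p(r)=\int_0^1\frac{1+z^2}{1+z^2\cot^2r}\,dz.$$
Thus $p>0$ and $p'>0$ on $(0,\pi/2)$, and $p\to4/3$ as $r\to\pi/2$.

**Proposition 5.** *The function $\mathcal I$ is finite, and $W=\psi u'-\psi'u$ satisfies*
$$W(r)=p(r)\,\mathcal I(r)+\int_r^{\pi/2}p'(\tau)\,\mathcal I(\tau)\,d\tau\ \ge0.\tag{14}$$
*In particular, $u/\psi$ is nondecreasing.*

*Proof.* We have $W'=-\psi G=-p\,G\cot^2r$. By Proposition 4, the positive part of $W'$ is integrable near $\pi/2$. So $W$ has a limit in $[-\infty,\infty)$ there.

Suppose this limit is not zero, and put $\varepsilon=\pi/2-r$. Then $(u/\psi)'=W/\psi^2$ eventually has a fixed sign and absolute value at least $c\,\varepsilon^{-4}$. Integrating gives $|u|\ge c'/\varepsilon$ for small $\varepsilon$. But (2) with $l=m$ gives $|u|=O(|\log\varepsilon|)$. So the limit is zero.

It follows that $\psi G$ is integrable near $\pi/2$, that $\mathcal I$ is finite, and that $W(r)=-\int_r^{\pi/2}p\,\mathcal I'$. Integration by parts gives (14). ∎

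**Proof of the inequalities in Theorem B.** Let $R_v=R(0)$ be the Jacobi operator of $v$. The expansion
$$A_v(0,r)=rI-\tfrac16r^3R_v+O(r^4)\tag{15}$$
shows that $u$, which extends smoothly to $r=0$, satisfies
$$u(r)=\beta r^2+O(r^3),\qquad6\beta=m+3\kappa-\overline{\rm Scal}/n.$$
Also $\psi=\frac{\pi}{2r}+O(r)$, so $u/\psi\to0$ as $r\to0$.

Proposition 5 now gives $u\ge0$, which is part 1. Hence $\beta\ge0$, which is part 3. For part 2, polar coordinates and Jensen's inequality give
$$\frac1{{\rm Vol}(M)}\int_M{\rm Vol}\,B(x,r)\,dx=|S^{n-1}|\int_0^r\!\!\int j(v,t)\,d\mu\,dt\ge|S^{n-1}|\int_0^re^{F(t)}dt,\tag{16}$$
and we apply part 1. ∎

## 6. The case of equality

A manifold locally isometric to a model gives equality in all three parts. We prove the converse.

**Step 1: equality forces $G\equiv0$.** Equality in part 1 or part 2 gives $u(r_0)=0$ for some $r_0\in(0,\pi/2)$. By monotonicity, $u$ and $W$ then vanish on $(0,r_0)$. Equality in part 3 gives $\beta=0$, and $W(r)\to3\pi\beta/2$ as $r\to0$.

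In every case $W(r)\to0$ as $r\to0$. Since $p'>0$ and $\mathcal I$ is continuous and nonnegative, (14) forces $\mathcal I\equiv0$. Hence $G\equiv0$.

**Step 2: the singular values.** Fix $\rho$ and integrate (12) along (3). The left side vanishes, and both terms on the right have nonnegative integral. So for almost every $\theta$, we have $\delta_v(s,t)=0$ for almost every $v$.

As $\rho$ varies, the corresponding values of $r=t-s$ are dense in $(0,\pi/2)$. The measure $\mu$ is invariant and has full support. By continuity, for all $v\in SM$ and $0<r<\pi/2$,
$$\text{every singular value of }A_v(0,r)\text{ is }\sin r\text{ or }\sin r\cos r.\tag{17}$$
Comparing with (15), every eigenvalue of $R_v$ is $1$ or $4$. So $1\le\sec\le4$.

**Step 3: local symmetry.** Let $A=A_v(0,\cdot)$, and let $S=A'A^{-1}$, a symmetric matrix. Hessian comparison gives
$$2\cot2t\le S(t)\le\cot t\qquad(0<t<\pi/2).$$
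Choose an orthonormal eigenbasis $e_i$ of $A^TA$ at $t=\pi/4$, and put $J_i=Ae_i$. Then $|J_i|/\sin t$ is nonincreasing and $|J_i|/(\sin t\cos t)$ is nondecreasing. Both tend to $1$ as $t\to0$. By (17), one of them equals $1$ at $\pi/4$, and so it is constant on $(0,\pi/4]$.

In the first case $\langle(\cot t-S)J_i,J_i\rangle=0$. The matrix $\cot t-S$ is semidefinite, so $J_i'=\cot t\,J_i$. Thus $J_i=\sin t\;e_i$ and $R(t)e_i=e_i$. In the second case the same argument gives $J_i=\sin t\cos t\;e_i$ and $R(t)e_i=4e_i$.

Hence $R(t)$ is constant on $[0,\pi/4]$, and $A_v(0,t)=R_v^{-1/2}\sin(tR_v^{1/2})$ there. Since $R_{-v}=R_v$, the metric in normal coordinates at any point is invariant under $w\mapsto-w$ near the origin. So $M$ is locally symmetric.

By Cartan's classification, the universal cover of $M$, being a symmetric space of positive curvature, is a CROSS. Its Jacobi operators have eigenvalues in $\{1,4\}$, so $M$ is locally isometric to a model. This completes the proof of Theorem B. ∎

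## 7. Proofs of the remaining statements

**Proof of Theorem A.** Scale so that ${\rm inj}=\pi/2$. Then ${\rm conj}\ge\pi/2$. Since ${\rm Vol}(M)\ge{\rm Vol}\,B(x,\pi/2)$ for every $x$, the inequality follows from Theorem B(2). The models give equality.

Conversely, equality implies that $M$ is locally isometric to a model $M_0$ and has the same volume as $M_0$. If $M_0$ is simply connected, it covers $M$ with degree one. Otherwise $M$ is the quotient of the unit sphere by a free isometric involution. This must be the antipodal map, so $M=\mathbb{RP}^n$. ∎

**Proof of Corollary C.** If ${\rm conj}<\infty$, scale it to $\pi/2$. Apply Theorem B(2) and use $\kappa\le m$. Equality forces $M$ to be locally a model with $k=m$, so $M$ has constant curvature $4$.

If there are no conjugate points, Theorem B applies after every rescaling. It gives $F(r)\ge m\log(\lambda^{-1}\sin\lambda r)$ whenever $0<\lambda r<\pi$. Letting $\lambda\to0$ shows that $u_0=F-m\log r\ge0$. The volume bound follows from (16), applied to balls in the universal cover with centres averaged over $M$.

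If equality holds at radius $r_0$, then $u_0=0$ on $(0,r_0)$. On that interval (10) gives
$$0=-u_0''+\frac{2u_0}{r^2}=\int\sum_i\Big[\sigma_i^{-2}-r^{-2}\big(1-2\log(\sigma_i/r)\big)\Big]d\mu .$$
By (11), every singular value of $A_v(0,r)$ equals $r$. By (15), $M$ is flat. The converse statements are clear. ∎

**Proof of Corollary D.** (1) Let $\ell$ be the period. Since $M$ is simply connected, the Bott–Samelson theorem gives $k\ge1$ [Bes, Ch. 7]. So some nonzero normal Jacobi field vanishes at $0$ and at a time in $(0,\ell)$. It also vanishes at $\ell$, by periodicity. Hence $2\,{\rm conj}\le\ell$, and therefore $\kappa(2\,{\rm conj})\le k$. Now apply Theorem B(3) and its equality case.

(2) We use two classical facts about a manifold with ${\rm inj}={\rm diam}=\pi/2$; see [Bes] and the survey [McK].

- It has the cohomology ring of a model $M_0$. Its geodesics are closed of length $\pi$ and have the same index as those of $M_0$.
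- It has the same volume as $M_0$ (Weinstein, Yang, Reznikov).

Together these say that equality holds in Theorem A. ∎

## Appendix. The conjecture of LeBrun and Mason

The conjecture in [LM, §5] makes two assertions. The first is that the moduli space of Zoll metrics on $S^2$ is connected. I do not settle it. The second says that the twistor correspondence reaches every totally real Lagrangian $\mathbb{RP}^2\subset\mathbb{CP}^2\setminus\mathcal Q$ homotopic to the standard one, where $\mathcal Q$ is the standard conic.

**Proposition.** *The second assertion is false.*

We use the following from [LM, §§2 and 4]. Suppose $N$ comes from a Zoll metric. Then every oriented tangent direction of $N$ is tangent to the oriented boundary of an embedded holomorphic disc that has boundary in $N$ and meets $\mathcal Q$ once, transversally.

*Proof.* Write $\mathbb{CP}^2\setminus\mathcal Q=X/\{\pm1\}$, where $X=\{\xi\eta+z^2=1\}\subset\mathbb C^3$. The symplectic form is a real multiple of the imaginary part of $\Upsilon=dz\wedge d\xi/(i\xi)$. The standard $\mathbb{RP}^2$ lifts to $S^2=\{\eta=\bar\xi,\ z\in\mathbb R\}\subset X$.

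The biholomorphisms
$$\Phi_\tau(\xi,\eta,z)=(e^{\tau z^2}\xi,\ e^{-\tau z^2}\eta,\ z)$$
preserve $\Upsilon$ and commute with $-1$. So $N=\Phi_3(S^2)/\{\pm1\}$ is totally real, Lagrangian, and isotopic to the standard $\mathbb{RP}^2$.

Suppose $N$ comes from a Zoll metric. Take a disc whose lifted boundary is tangent to the circle $z=1/\sqrt2$ in the direction of decreasing $\arg\xi$. Its double cover, branched at the point of $\mathcal Q$, is an odd meromorphic map $\zeta\mapsto(\xi,\eta,z)$ on the unit disc whose only pole is a simple one at $0$. Place the tangency at $\zeta=1$.

The function $z$ is real on $\zeta=e^{i\theta}$. Schwarz reflection and the tangency give $z=\cos\theta/\sqrt2$ there. Put $B=\frac34(1+\zeta^2)$, so that ${\rm Re}\,B=3z^2$ on the boundary.

The map $(e^{-B}\xi,e^{B}\eta,z)$ is odd, has a simple pole, and sends the boundary into $S^2$. By reflection, its boundary is a unit speed great circle, with highest point at $\theta=0$. At that point its longitude has derivative $\pm\sqrt2$. Therefore
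$$\frac{d}{d\theta}\arg\xi\,\Big|_{\theta=0}=\pm\sqrt2+\frac32>0,$$
which contradicts the choice of direction. ∎

## References

[Ber] M. Berger, *Une borne inférieure pour le volume d'une variété riemannienne en fonction du rayon d'injectivité*, Ann. Inst. Fourier 30 (1980).

[BK] M. Berger and J. Kazdan, *A Sturm–Liouville inequality with applications to an isoperimetric inequality for volume in terms of injectivity radius, and to wiedersehen manifolds*, in General Inequalities 2, Birkhäuser, 1980.

[Bes] A. Besse, *Manifolds all of whose geodesics are closed*, Springer, 1978.

[C1] C. Croke, *Curvature free volume estimates*, Invent. Math. 76 (1984).

[C2] C. Croke, *Volumes of balls in manifolds without conjugate points*, Internat. J. Math. 3 (1992).

[G] L. Green, *Auf Wiedersehensflächen*, Ann. of Math. 78 (1963).

[LM] C. LeBrun and L. J. Mason, *Zoll manifolds and complex surfaces*, J. Differential Geom. 61 (2002), 453–535.

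[McK] B. McKay, *Summary of progress on the Blaschke conjecture*, arXiv:1309.1326.

[S] K. Song, *Blaschke conjecture and complex geometry*, arXiv:2609.23822.

[W] B. Wilking, *A duality theorem for Riemannian foliations in nonnegative sectional curvature*, Geom. Funct. Anal. 17 (2007).
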